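\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\X}{\bm X}
\newcommand{\Z}{\bm Z}
\newcommand{\T}{\bm T}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\amp}{\mathrm{AMP}}
\newcommand{\thc}{\theta_{\rm c}}
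\DeclareMathOperator{\Tr}{Tr}

\title{Hardness of Tensor PCA Implies That Message Passing\\ Is Optimal for Spiked Tensor Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how accurately a polynomial time algorithm can estimate a uniformly distributed signal of fixed rank from noisy tensors of several orders, which may include a matrix and a warm start. Assuming the tensor PCA conjecture, we prove that no such algorithm improves on approximate message passing by any constant. For tensors of order at most three we need only that tensor PCA is hard at every constant signal-to-noise ratio, and this assumption is also necessary. Under these assumptions we obtain the conjectured hard phase of the spiked matrix--tensor model, with its exact boundary. We also show that the quantity $\beta\ip{u,v}^{k-2}$, which decides whether power iteration converges from a warm start $u$, decides whether any efficient algorithm succeeds, provided $n^{-1/4+\varepsilon}\le\ip{u,v}\ll1$. Its critical value is $\sqrt{(k-2)^{k-2}/(k(k-1)^{k-1})}$.
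\end{abstract}

\section{Introduction}

Noisy low-rank tensors arise as empirical moments of latent variable models, as adjacency arrays of hypergraphs and as multiway measurements. Their basic statistical model is tensor PCA \cite{RM}, in which a unit vector $v\in\R^n$ is to be estimated from $\beta v^{\otimes k}+\Z$, and $\Z$ has independent $\cN(0,1/n)$ entries. Such a tensor seldom comes alone. One usually has moments of lower order as well, or a rough guess of $v$. This leads to the model
\begin{equation}\label{e:mixed}
\X_p=\beta_p v^{\otimes p}+\Z_p,\qquad 1\le p\le k,
\end{equation}
with $v$ uniform on the sphere and independent noise tensors. The vector $\X_1$ serves as a warm start.

If only a matrix is observed, its leading eigenvector becomes informative at an explicit signal strength of order one \cite{BN}. A tensor of order $k\ge3$ also determines $v$ at strengths of order one, but the known efficient algorithms need $\beta\gtrsim n^{(k-2)/4}$ \cite{RM,HSS}. When several orders are observed together, this gap raises two questions.

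\textbf{Warm starts.} Huang, Huang, Yang and Cheng \cite{HHYC} showed that power iteration started at $u$ converges if $|\beta\ip{u,v}^{k-2}|\ge n^\varepsilon$, and does not converge in a bounded number of steps if this quantity is at most $n^{-\varepsilon}$. With several spikes their criterion involves $\max_j|\beta_j\ip{u,v_j}^{k-2}|$. Wu and Zhou \cite{WZ} refined the case of a random start, and Richard and Montanari \cite{RM} found how much side information approximate message passing (AMP) needs. These results concern particular algorithms, which from a random start are worse than tensor unfolding by a power of $n$. Is there also a much better way to use a warm start?

\textbf{The hard phase.} For constant $\beta_p$, AMP attains an accuracy given by a recursion called state evolution. In an open set of parameters, the hard phase, it falls short of the Bayes estimator \cite{LMLKZ,SM}. AMP is conjectured to be optimal there among polynomial time algorithms; see \cite{SM} for the matrix--tensor model. Optimality of AMP has been proved, mainly in matrix and regression problems, within restricted classes: first order methods \cite{CMW,MWu}, polynomials of constant degree \cite{MWe}, and polynomials of growing degree \cite{Li,FJSW}. Reductions apply to all efficient algorithms, and they give evidence for the exponent $(k-2)/4$ \cite{BB,BH}. These reductions lose unbounded factors in the signal strength, so they cannot locate a phase boundary.

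\subsection{Our Contributions}

We answer both questions by a reduction from tensor PCA itself. The hypothesis contains no sharp constant, but the conclusion is sharp. Put $\xi(q)=\sum_p\beta_p^2q^p$ and define
\begin{equation}\label{e:se}
f(q)=\frac{\xi'(q)}{1+\xi'(q)},\qquad q_0=0,\quad q_{t+1}=f(q_t),\qquad q_\amp=\inf\{q>0:f(q)<q\}.
\end{equation}
The number $q_\amp$ is the limit of state evolution with an infinitesimal amount of additional side information.

\textbf{Optimal accuracy.} If tensor PCA is hard, then no polynomial time estimator has squared correlation with $v$ above $q_\amp+o(1)$. We prove this for all orders, all fixed ranks and arbitrary core tensors. The result is conditional, and it uses the uniform prior. It does not cover sparse or Boolean priors.

\textbf{Warm start criterion.} If tensor PCA is hard and $n^{-1/4+\varepsilon}\le\ip{u,v}\ll1$, efficient recovery has a sharp transition at an explicit value of $\beta\ip{u,v}^{k-2}$. With several spikes the same holds for $\max_j|\beta_j\ip{u,v_j}^{k-2}|$. In this range the criteria of \cite{HHYC} therefore govern all efficient algorithms.

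\textbf{Method.} We reveal the projection of the signal on $O(\log^2n)$ directions, chosen as message passing would choose them. This gives away squared correlation close to $q_\amp$. On the orthogonal complement the data form a new model of the same type. Its vector part carries only $O(1)$ bits of information, and its matrix part is below the spectral threshold. Given such matrices, the signal is, up to contiguity, a known and well conditioned linear image of an isotropic Gaussian vector. We can therefore draw the matrices first and let the unknown spike of a tensor PCA instance supply that vector. The sharp constant is decided by the matrices, which we generate ourselves. The instance is needed only for the orders three and higher, where losing a constant does no harm.

Several ingredients come from earlier work. Gaussian conditioning is used as in \cite{Bol,HHYC}, and the orthogonalized form of AMP follows \cite{MWu}. That recentering at a fixed point of message passing removes the external field is familiar for spherical spin glasses; see in particular \cite{HMP}. Comparing a quadratic Gibbs measure on the sphere with a Gaussian is classical; see \cite{KGM}. We also use Gaussian cloning \cite{BBH}, partial traces \cite{HSSS}, and the random matrix estimates of \cite{BBvH}.

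\subsection{Notations}

We write $\ip{\cdot,\cdot}$ and $\|\cdot\|_2$ for the Euclidean inner product and norm of arrays, $\|\cdot\|$ for the operator norm, and $\preceq$ for the semidefinite order. For $A\in\R^{n\times r}$ and $C\in\otimes^p\R^r$, the tensor $A^{\otimes p}C$ is obtained by applying $A$ to each index of $C$. \emph{Noise in dimension $n$} has independent $\cN(0,1/n)$ entries, and different noise tensors are independent. ``With high probability'' means with probability tending to one. The constants $c,C>0$ do not depend on $n$.

Algorithms are randomized and know the parameters of the model. We work over the reals, and count arithmetic, Gaussian sampling and spectral decompositions as polynomial time operations. An \emph{efficient estimator} is a polynomial time algorithm whose output is a unit vector.

Sections \ref{s:one} and \ref{s:r} contain the results for rank one and rank $r$. Section \ref{s:num} evaluates them in examples, and Section \ref{s:proof} gives the proofs.

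\section{Main Results}

\subsection{Rank one spiked tensor model}\label{s:one}

Fix $k\ge3$. In the following two assumptions $x$ is uniform on the unit sphere of $\R^d$, the noise is in dimension $d$, and $d\to\infty$.

\begin{assumption}[Tensor PCA conjecture]\label{a:poly}
Let $p_0$ be the odd number in $\{k,k+1\}$. For every $\varepsilon>0$, every efficient estimator $\widehat x$ with input $d^{(p_0-2)/4-\varepsilon}x^{\otimes p_0}+\Z$ satisfies $\ip{\widehat x,x}\to0$ in probability.
\end{assumption}

\begin{assumption}[Hardness at constant strength]\label{a:const}
For every constant $b$, every efficient estimator $\widehat x$ with input $(bx^{\otimes j}+\Z_j)_{3\le j\le k}$ satisfies $\ip{\widehat x,x}\to0$ in probability.
\end{assumption}

Assumption \ref{a:poly} is the usual conjecture, at a single order. It is supported by low-degree lower bounds \cite{KWB,FS} and by reductions from hypergraph planted clique and noisy XOR \cite{BB,BH}. For $k=3$, Assumption \ref{a:const} says only that tensor PCA cannot be solved efficiently at any constant signal strength.

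\begin{theorem}\label{t:one}
Consider \eqref{e:mixed} with constants $\beta_1,\dots,\beta_k\ge0$, and let $\zeta>0$.
\begin{enumerate}
\item For each $t$, some efficient estimator has $\ip{\widehat v,v}^2\ge q_t-\zeta$ with high probability. Given $\beta_2,\dots,\beta_k$, we have $q_t\to q_\amp$ for all but countably many $\beta_1$.
\item Under either Assumption \ref{a:poly} or Assumption \ref{a:const}, every efficient estimator has
\[
\ip{\widehat v,v}^2\le q_\amp+\zeta\qquad\text{with high probability.}
\]
\item Conversely, if this bound holds for all $\beta_1,\dots,\beta_k$ and $\zeta$, then Assumption \ref{a:const} holds.
\end{enumerate}
\end{theorem}

The spiked matrix--tensor model is the case in which only $\beta_2$ and $\beta_k$ are nonzero. The observations of \cite{SM} are obtained from ours by symmetrization, with noise parameters $1/\Delta_2=2\beta_2^2$ and $1/\Delta_k=k\beta_k^2$. Our lower bounds thus apply to them.

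\begin{corollary}[Hard phase]\label{c:mt}
In the spiked matrix--tensor model, let $2\beta_2^2<1$. Under either assumption, for every constant $\beta_k$, all efficient estimators have $\ip{\widehat v,v}\to0$ in probability. Under Assumption \ref{a:poly} this remains true for $\beta_k=n^{(k-2)/4-\varepsilon}$, for every $0<\varepsilon<1/4$.
\end{corollary}

For $2\beta_2^2>1$ the top eigenvector of $\X_2+\X_2^\top$ is correlated with $v$ \cite{BN}. So a tensor which is far more than strong enough to determine $v$ does not move the computational threshold of the matrix at all.

We turn to warm starts of vanishing correlation. Let
\begin{equation}\label{e:mu}
\mu=\mu_n\to0,\qquad \mu\ge n^{-1/4+\varepsilon}\quad\text{for some fixed }\varepsilon\in(0,1/4),
\end{equation}
and suppose that we observe $y=\mu v+z$ and $\X=\beta v^{\otimes k}+\Z$, where $z$ is a noise vector. The initialization $u=y/\|y\|_2$ then has $\ip{u,v}=(1+o_\bP(1))\mu$. Define
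\[
\thc=\left(\frac{(k-2)^{k-2}}{k(k-1)^{k-1}}\right)^{1/2}.
\]

\begin{corollary}[Warm start threshold]\label{c:warm}
Let $\beta\mu^{k-2}=\theta>0$ be constant.
\begin{enumerate}
\item If $\theta>\thc$, some efficient estimator has $|\ip{\widehat v,v}|\to1$ in probability.
\item If $\theta<\thc$, let $s$ be the smallest positive solution of $s=1+k\theta^2s^{k-1}$, and let $\zeta>0$. Some efficient estimator has $\ip{\widehat v,v}^2\ge(s-\zeta)\mu^2$ with high probability. Under Assumption \ref{a:poly}, every efficient estimator has $\ip{\widehat v,v}^2\le(s+\zeta)\mu^2$ with high probability.
\end{enumerate}
\end{corollary}

The exponent $1/4$ in \eqref{e:mu} cannot be increased. For $\mu\le n^{-1/4-\varepsilon}$ the strength $\theta\mu^{2-k}$ exceeds $n^{(k-2)/4}$ by a power of $n$, and $v$ can be recovered without a warm start \cite{HSS}.

\subsection{General Results: rank-$r$ spiked tensor model}\label{s:r}

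Fix $r$ and finitely many core tensors $C_\ell\in\otimes^{p_\ell}\R^r$ with $1\le p_\ell\le k$. They need not be symmetric or diagonal. Let $V=(v_1,\dots,v_r)$ be uniform among $n\times r$ matrices with orthonormal columns. Let $\mu$ either equal $1$ or satisfy \eqref{e:mu}, and write $\omega=\lim\mu^2\in\{1,0\}$. We observe
\begin{equation}\label{e:gen}
\X_\ell=\mu^{2-p_\ell}\,V^{\otimes p_\ell}C_\ell+\Z_\ell .
\end{equation}
For $Q\in\R^{r\times r}$ put
\[
\xi(Q)=\sum_\ell\ip{C_\ell,Q^{\otimes p_\ell}C_\ell},\qquad \Gamma(Q)=\nabla\xi(Q).
\]
The quantity $\ip{\Gamma(Q),R}$ is a sum of terms $\ip{C_\ell,(Q\otimes\cdots\otimes R\otimes\cdots\otimes Q)C_\ell}$. Hence, on $\{Q\succeq0\}$, the map $\Gamma$ is increasing and takes positive semidefinite values. For $\delta\ge0$, state evolution is the recursion
\begin{equation}\label{e:ser}
Q_0(\delta)=0,\quad Q_{t+1}(\delta)=f_\delta(Q_t(\delta)),\qquad
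f_\delta(Q)=(\Gamma(Q)+\delta I)\big(I+\omega(\Gamma(Q)+\delta I)\big)^{-1}.
\end{equation}
The parameter $\delta$ corresponds to the additional observations $\sqrt\delta\,\mu v_a+z_a$, $1\le a\le r$. We write $Q_t=Q_t(0)$.

The function $y\mapsto y/(1+\omega y)$ is operator monotone, so $Q_t(\delta)$ increases in $t$ and in $\delta$. We call the model \emph{bounded} if $\sup_t\|Q_t(\delta_0)\|<\infty$ for some $\delta_0>0$. This always holds when $\mu=1$. For a bounded model and $\delta\le\delta_0$, let
\[
Q(\delta)=\lim_{t\to\infty}Q_t(\delta),\qquad Q_\amp=\lim_{\delta\downarrow0}Q(\delta).
\]

The first theorem is a version of the known state evolution results \cite{RM,LMLKZ}. We prove it because we need it in the generality of \eqref{e:gen}. The second is our main result.

\begin{theorem}\label{t:alg}
For every $t$, unit vector $a\in\R^r$ and $\zeta>0$, some efficient estimator has $\ip{\widehat v,Va}^2\ge\mu^2(a^\top Q_ta-\zeta)$ with high probability.
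\end{theorem}

\begin{theorem}\label{t:hard}
Let the model \eqref{e:gen} be bounded. Suppose that Assumption \ref{a:poly} holds, or that $\mu=1$ and Assumption \ref{a:const} holds. Then for every efficient estimator and every $\zeta>0$, with high probability,
\[
\ip{\widehat v,Va}^2\le\mu^2\big(a^\top Q_\amp a+\zeta\big)\qquad\text{for all unit vectors }a\in\R^r.
\]
\end{theorem}

The two bounds agree whenever the monotone function $Q(\delta)$ is continuous at $0$. In every case the bound of Theorem \ref{t:hard} is attained once an arbitrarily small amount $\delta>0$ of side information is supplied.

For the orthogonal model of \cite{HHYC} with one warm start, fix real numbers $m_j$ and $\theta_j\ne0$, and observe
\[
y=\mu\sum_{j=1}^rm_jv_j+z,\qquad \X=\sum_{j=1}^r\beta_jv_j^{\otimes k}+\Z,\qquad\beta_j=\theta_j\mu^{2-k},
\]
with $\mu$ as in \eqref{e:mu}. For $u=y/\|y\|_2$, the quantity $\max_j|\beta_j\ip{u,v_j}^{k-2}|$ converges in probability to $\theta:=\max_j|\theta_jm_j^{k-2}|$.

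\begin{corollary}\label{c:warmr}
If $\theta>\thc$, some efficient estimator has $\|V^\top\widehat v\|_2\to1$ in probability. If $\theta<\thc$ and Assumption \ref{a:poly} holds, every efficient estimator has $\|V^\top\widehat v\|_2=O_\bP(\mu)$.
\end{corollary}

\section{Numerical Examples}\label{s:num}

The numbers in this section come from the formulas above, not from simulation. For $k=3,4,5,6$ the threshold $\thc$ is about $0.289$, $0.192$, $0.145$, $0.117$. For $k=3$ and $\theta<\thc$ we have $s=2/(1+\sqrt{1-12\theta^2})<2$. So under Assumption \ref{a:poly} an efficient estimator cannot even double the squared correlation of its warm start below $\thc$, while above $\thc$ it recovers $v$.

For an example at constant strength, take $k=3$, $\beta_1^2=12/323$, $\beta_2=0$ and $3\beta_3^2=2000/323$. The fixed points of $f$ are $0.05$, $0.15$ and $0.8$. The replica formula \cite{LMLKZ,SM} for the Bayes estimator selects the maximizer of $\xi(q)+q+\log(1-q)$, which is $0.8$. Under Assumption \ref{a:const} the best squared correlation in polynomial time is $0.05$.

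\section{Proof of main theorems}\label{s:proof}

\subsection{Proof of Theorem \ref{t:alg}}

We collect the data as $\X=\Phi(V)+\Z$ in $\cH=\bigoplus_\ell\otimes^{p_\ell}\R^n$, where $\Phi(A)=(\mu^{2-p_\ell}A^{\otimes p_\ell}C_\ell)_\ell$. Then
\begin{equation}\label{e:kernel}
\ip{\Phi(A),\Phi(A')}=\xi_n(A^\top A'),\qquad \xi_n(Q)=\mu^4\xi(Q/\mu^2).
\end{equation}
Let $\Gamma_n(Q)=\nabla\xi_n(Q)=\mu^2\Gamma(Q/\mu^2)$.

Given a subspace $S\subset\R^n$, split each tensor factor as $S\oplus S^\perp$. This gives an orthogonal decomposition $\cH=\bigoplus_j\cH_j(S)$, where $j$ counts the factors in $S^\perp$. If the columns of $A$ lie in $S$ and those of $W$ in $S^\perp$, the component of $\Phi(A+W)$ in $\cH_j(S)$ is its part of degree $j$ in $W$.

Call a sequence $(S_t,A_t)_{t\ge0}$ \emph{nested} if $\{0\}=S_0\subset S_1\subset\cdots$, the columns of $A_t\in\R^{n\times r}$ lie in $S_t$, and $P_{t-1}A_t=A_{t-1}$. Here $P_t$ is the projection on $S_t$, and $P_t^\perp=I-P_t$. The spaces $\cK_t=\cH_0(S_t)\oplus\cH_1(S_t)$ increase with $t$. For $W$ with columns in $S_t^\perp$ define
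\[
J_t(W)=D\Phi_{A_t}[W]-D\Phi_{A_{t-1}}[W],\qquad
\Delta_t=\Gamma_n(A_t^\top A_t)-\Gamma_n(A_{t-1}^\top A_{t-1}).
\]
Throughout, $\cK_{-1}=\{0\}$ and every term containing the index $-1$ is omitted. Both theorems rely on the next lemma.

\begin{lemma}\label{l:J}
The element $J_t(W)$ lies in $\cH_1(S_t)$ and is the projection of $D\Phi_{A_t}[W]$ on $\cK_t\ominus\cK_{t-1}$. Moreover,
\[
J_t^*J_t(W)=W\Delta_t,\qquad
J_t^*\Phi(V)=P_t^\perp V\big(\Gamma_n(A_t^\top V)-\Gamma_n(A_{t-1}^\top V)\big)^\top .
\]
\end{lemma}

\begin{proof}
Each term of $D\Phi_{A_t}[W]$ has one factor in $S_t^\perp\subset S_{t-1}^\perp$ and all others in $S_t$. Projecting it on $\cK_{t-1}$ therefore projects those other factors on $S_{t-1}$, which replaces $A_t$ by $A_{t-1}$. This proves the first statement. Differentiating \eqref{e:kernel} gives, for $A\in\{A_t,A_{t-1}\}$,
\[
\ip{D\Phi_A[W],D\Phi_A[W']}=\ip{\Gamma_n(A^\top A),W^\top W'},\qquad
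\ip{D\Phi_A[W],\Phi(V)}=\ip{\Gamma_n(A^\top V),W^\top V}.
\]
We subtract these identities for the two values of $A$, using the first statement for $J_t^*J_t$.
\end{proof}

In both applications, $(S_t,A_t)$ is determined by $V$, by auxiliary randomness drawn before step $t$, and by the projection of $\Z$ on $\cK_{t-1}$. Call this information the \emph{past}. Orthogonal projections of an isotropic Gaussian vector are independent. By induction on $t$, given the past, the projection of $\Z$ on $\cK_{t-1}^\perp$ is thus still isotropic Gaussian with variance $1/n$. Lemma \ref{l:J} then gives
\begin{equation}\label{e:field}
J_t^*\X=P_t^\perp V\big(\Gamma_n(A_t^\top V)-\Gamma_n(A_{t-1}^\top V)\big)^\top+n^{-1/2}P_t^\perp G_t\Delta_t^{1/2},
\end{equation}
where $G_t\in\R^{n\times r}$ is standard Gaussian and independent of the past.

\begin{proof}[Proof of Theorem \ref{t:alg}]
Let $\bar\Sigma_t=I-\omega Q_t$ and $\bar\Delta_t=\Gamma(Q_t)-\Gamma(Q_{t-1})\succeq0$. By \eqref{e:ser},
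\begin{equation}\label{e:ids}
\bar\Sigma_{t+1}^{-1}=\bar\Sigma_t^{-1}+\omega\bar\Delta_t,\qquad Q_{t+1}-Q_t=\bar\Sigma_{t+1}\bar\Delta_t\bar\Sigma_t .
\end{equation}
Let $\bar\Pi_t$ be the projection on the range of $\bar\Delta_t$. Starting from $A_0=0$, the algorithm computes the nested sequence
\[
H_t=(J_t^*\X)\bar\Pi_t,\qquad A_{t+1}=A_t+H_t\bar\Sigma_{t+1},\qquad S_{t+1}=S_t+\operatorname{range}H_t .
\]
We show by induction that
\begin{equation}\label{e:ind}
\|A_t-P_tV\|=o_\bP(\mu),\qquad \mu^{-2}A_t^\top A_t\to Q_t\quad\text{in probability}.
\end{equation}
Suppose this holds up to time $t$. Then $\mu^{-2}A_s^\top V\to Q_s$ for $s\le t$, and $V^\top P_t^\perp V\to\bar\Sigma_t$. By \eqref{e:field},
\[
H_t=\mu^2P_t^\perp V(\bar\Delta_t+o_\bP(1))+\mu n^{-1/2}P_t^\perp G_t(\bar\Delta_t^{1/2}+o_\bP(1)).
\]
Since $\mu\sqrt n\to\infty$, it follows that
\[
\mu^{-2}H_t^\top V\to\bar\Delta_t\bar\Sigma_t,\qquad
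\mu^{-2}H_t^\top H_t\to\bar\Delta_t+\omega\bar\Delta_t\bar\Sigma_t\bar\Delta_t=\bar\Delta_t\bar\Sigma_t\bar\Sigma_{t+1}^{-1}.
\]
With $A_t^\top H_t=0$ and \eqref{e:ids}, this gives the second part of \eqref{e:ind} at time $t+1$. It also gives $H_t^\top(V-H_t\bar\Sigma_{t+1})=o_\bP(\mu^2)$. Because $H_t=H_t\bar\Pi_t$, the nonzero singular values of $H_t$ are at least $c\mu$ with high probability. So the projection of $V$ on the range of $H_t$ is $H_t\bar\Sigma_{t+1}+o_\bP(\mu)$, which is the first part.

If $a^\top Q_ta>0$ we output $A_ta/\|A_ta\|_2$. Otherwise there is nothing to prove.
\end{proof}

\subsection{Proof of Theorem \ref{t:hard}}

We use two elementary operations. The first is \emph{splitting}. From an observation $\T+\Z$ and weights with $\sum c_i^2\le1$, one can produce observations $c_i\T+\Z_i$ with independent noise. To do so, complete $(c_i)$ to a unit vector, take an orthogonal matrix with this first column, and apply it to $\T+\Z$ followed by fresh noise tensors. In particular a signal can always be weakened.

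The second is a step of power iteration on fresh noise. Let $\T=b\sum_j\theta_jv_j^{\otimes p}+\Z$ with fixed $\theta_j\ne0$, let $u$ be a unit vector with $(u,V)$ independent of $\Z$, and put $m=\|V^\top u\|_2$. Then $\T[u^{\otimes(p-1)}]$ is the sum of a noise vector $z$ and a vector of length at least $cbm^{p-1}$ in the range of $V$. With probability $1-O(e^{-n^c})$ we have $\|z\|_2\le2$ and $\|V^\top z\|_2\le n^{-1/3}$. In that case the next normalized iterate $u'$ satisfies, for a constant $c_0\in(0,1)$ and large $n$,
\begin{equation}\label{e:power}
\|V^\top u'\|_2\ge c_0\min\{1,bm^{p-1}\}\qquad\text{whenever }bm^{p-1}\ge n^{-1/4}.
\end{equation}
Also, $\|V^\top u'\|_2\to1$ if $bm^{p-1}\to\infty$.

The following lemma is the only place where the hardness assumptions enter.

\begin{lemma}\label{l:list}
Make the assumption of Theorem \ref{t:hard}. Let $d=d_n\asymp n$ be efficiently computable, and let $B,c>0$ be constants. Suppose that a polynomial time algorithm receives
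\[
\T_j=B\mu^{2-j}x^{\otimes j}+\Z_j,\qquad3\le j\le k,
\]
in dimension $d$, and outputs a list of unit vectors. The probability that some $y$ in the list has $|\ip{y,x}|\ge c\mu$ tends to zero.
\end{lemma}

\begin{proof}
Suppose that this probability is bounded below along a subsequence. We construct an estimator which contradicts the assumption. If several $n$ have the same $d_n$, it tries all of them and merges the lists.

By a standard net argument, $\sup_{\|y\|_2=1}|\ip{\Z,y^{\otimes p}}|\le C_p$ with high probability. Suppose a list contains a vector with $|\ip{y,x}|\ge c'$, and let $\widehat x$ maximize $|\ip{bx^{\otimes p}+\Z,y^{\otimes p}}|$ over the list. However the list depends on $\Z$, we have
\begin{equation}\label{e:select}
|\ip{\widehat x,x}|^p\ge (c')^p-2C_p/b .
\end{equation}
Under Assumption \ref{a:const} and $\mu=1$, take $b\ge\max\{B,4C_3/c^3\}$, weaken the input to strength $B$, and run the algorithm. Then \eqref{e:select} with $p=3$ gives the contradiction.

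Now consider Assumption \ref{a:poly}. Let $\varepsilon$ be as in \eqref{e:mu}, or $\varepsilon=1/8$ if $\mu=1$. Take an input of order $p_0$ and strength $d^{(p_0-2)/4-\varepsilon/4}$, and split it into a large constant number of copies. The partial trace $\T\mapsto d^{-1/2}\sum_i\T_{ii\,\cdots}$ lowers the order by two, divides the strength by $\sqrt d$, and maps noise to noise. So we obtain independent observations of each odd order $j\le p_0$, with strengths $\asymp d^{(j-2)/4-\varepsilon/4}$.

Normalize the observation of order one to a unit vector $u$. With high probability $\ip{u,x}\asymp d^{-1/4-\varepsilon/4}$. For even $j$, contracting a separate observation of order $j+1$ with $u$ gives one of order $j$ and strength $\asymp d^{(j-2)/4-\varepsilon/2}$. All these strengths exceed $B\mu^{2-j}$ for $j\ge3$ and large $n$.

To weaken them to exactly $B\mu^{2-j}$ we need the value of $\ip{u,x}$. We try every multiple of $d^{-k}$ in $(0,1]$ for which the weakening is possible, run the algorithm each time, and merge the lists. For the nearest multiple the strengths are correct up to $o(d^{-1/2})$. Given $x$ and $u$, the input of that run is then within total variation distance $o(1)$ of $(\T_j)$.

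Finally, apply $\lceil1/\varepsilon\rceil$ steps of power iteration to every vector in the list, using a reserved observation of order three for each step. By \eqref{e:power}, a step raises a correlation $m\gtrsim\mu$ to at least $\min\{c_0,d^{\varepsilon/2}m\}$. With probability bounded below, the new list thus contains a vector of correlation at least $c_0$. We apply \eqref{e:select} to the original input.
\end{proof}

The second lemma lets us draw subcritical spiked matrices before drawing their signal. Let $(B_\alpha)$ be a finite family of $r\times r$ matrices and $M=(M_\alpha)$ a family of $N\times N$ matrices. We identify $\R^{N\times r}$ with $\R^N\otimes\R^r$ and define
\begin{equation}\label{e:S}
\cS(R)=\sum_\alpha\big(B_\alpha RB_\alpha^\top+B_\alpha^\top RB_\alpha\big),
\end{equation}
\[
\cM=\sum_\alpha\big(M_\alpha\otimes B_\alpha+M_\alpha^\top\otimes B_\alpha^\top\big),\qquad
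\cA=I_N\otimes(I+\cS(I))-\cM .
\]
The map $\cS$ is self-adjoint on the Euclidean space $\R^{r\times r}$, and $\|\cS\|$ denotes its norm there.

\begin{lemma}\label{l:matrix}
For every $r$ and $\kappa\in(0,1)$ there is $c_1>0$ such that the following holds as $N\to\infty$, uniformly over families with $\|\cS\|\le1-\kappa$. Define two measures on pairs $(U,M)$, with noise in dimension $N$.
\begin{itemize}
\item Under $\bP$, the entries of $U\in\R^{N\times r}$ are independent $\cN(0,1/N)$, and $M_\alpha=UB_\alpha U^\top+\Z_\alpha$.
\item Under $\bQ$, we draw $M_\alpha=\Z_\alpha$. If $\cA\succeq c_1I$ we draw $U\sim\cN(0,\cA^{-1}/N)$, and otherwise we discard the sample. Thus $\bQ$ has mass at most one.
\end{itemize}
Then $\bP(\cA\succeq c_1I)\to1$, and on this event $d\bP/d\bQ=O_\bP(1)$.
\end{lemma}

\begin{proof}
We first compare densities. Take as reference the law under which $U$ and $M$ are independent noise. With $R=U^\top U$, the logarithms of the densities of $\bP$ and $\bQ$ are, on $\{\cA\succeq c_1I\}$,
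\[
\frac N2\ip{U,\cM U}-\frac N4\ip{R,\cS(R)}
\qquad\text{and}\qquad
\frac12\log\det\cA+\frac N2\ip{U,\cM U}-\frac N2\ip{R,\cS(I)} .
\]
Their difference is
\[
\log\frac{d\bP}{d\bQ}=-\frac12\Big(\log\det\cA-\frac N2\Tr\cS(I)\Big)-\frac N4\ip{R-I,\cS(R-I)} .
\]
Under $\bP$ we have $R=I+O_\bP(N^{-1/2})$. It remains to show that, under $\bP$,
\begin{equation}\label{e:goal}
\cA\succeq c_1I\ \text{ with high probability},\qquad \log\det\cA=\frac N2\Tr\cS(I)+O_\bP(1).
\end{equation}

We use \cite[Theorem 2.1 and Corollary 2.9]{BBvH}, in the following form. Let $Y=F_0+\sum_ig_iF_i$, with symmetric $D\times D$ matrices $F_i$ and independent standard Gaussians $g_i$. Let $Y_{\rm free}=F_0\otimes1+\sum_iF_i\otimes s_i$, where $(s_i)$ is a free semicircular family with trace $\tau$. Put $\sigma^2=\|\sum_{i\ge1}F_i^2\|$, and let $\nu^2$ be the norm of the covariance matrix of the entries of $Y$.
\begin{itemize}
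\item[(a)] With probability at least $1-e^{-w^2}$, every eigenvalue of $Y$ lies within distance $C\big((\nu\sigma)^{1/2}(\log D)^{3/4}+\nu w\big)$ of the spectrum of $Y_{\rm free}$.
\item[(b)] For smooth compactly supported $h$, we have $|\E\Tr h(Y)-(\Tr\otimes\tau)h(Y_{\rm free})|\le C_hD\nu^2\sigma^2$.
\end{itemize}

Condition on $U$, assuming $\|U\|^2\le1+\kappa/2$, which holds with high probability. Then $\cM=\cM_0+\cG$, where
\[
\cM_0=(U\otimes I)\sum_\alpha\big(B_\alpha\otimes B_\alpha+B_\alpha^\top\otimes B_\alpha^\top\big)(U\otimes I)^\top,\qquad \cG=\sum_ig_iF_i,
\]
and $F_i=N^{-1/2}(e_ae_b^\top\otimes B_\alpha+e_be_a^\top\otimes B_\alpha^\top)$ for $i=(\alpha,a,b)$. The sum in $\cM_0$ is the matrix of $\cS$. So $\|\cM_0\|\le1-\kappa/2$, and $\cM_0$ has rank at most $r^2$. Since $\sum_\alpha\|B_\alpha\|_2^2=\frac12\Tr\cS(I)\le r$, we have $\nu^2=O(1/N)$. The positive map $\cE(Y)=\sum_iF_iYF_i$ acts by
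\[
\cE(P\otimes R')=\frac{\Tr P}N\,I_N\otimes\cS(R')+\frac1N\,P^\top\otimes\sum_\alpha\big(B_\alpha R'B_\alpha+B_\alpha^\top R'B_\alpha^\top\big).
\]
On matrices $I_N\otimes R'$ it therefore acts as $\cS+O(1/N)$. Moreover $\cM_0^2\preceq P\otimes I$, where $P$ is the projection on the range of $U$. For large $N$ and all $j$ it follows that
\begin{equation}\label{e:E}
\|\cE(I)-I_N\otimes\cS(I)\|=O(1/N),\quad \|\cE^j(I)\|\le\sqrt r\,(1-\kappa/2)^j,\quad \|\cE(\cM_0^2)\|=O(1/N).
\end{equation}
In particular $\sigma=O(1)$.

We now factor the free model, as in \cite{Leh}. On the full Fock space $s_i=l_i+l_i^*$, where $l_i^*l_j=\delta_{ij}$, each $l_i^*$ annihilates the vacuum, and $\tau$ is the vacuum state. Put $\cL=\sum_iF_i\otimes l_i$, and write $Y$ for $Y\otimes1$. Then $\cL^*Y\cL=\cE(Y)$. So $\|\cL^j\|^2=\|\cE^j(I)\|$, and by \eqref{e:E} the inverses $(1-t\cL)^{-1}$, $0\le t\le1$, are uniformly bounded. Hence
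\[
\cA_t:=1+t^2\cE(I)-t\,\cG_{\rm free}=(1-t\cL)^*(1-t\cL)\succeq c .
\]
Since $\|\cM_0\cL\|^2=\|\cE(\cM_0^2)\|=O(1/N)$, we also have, for large $N$,
\[
\cA_1-\cM_0=(1-\cL)^*(1-\cM_0)(1-\cL)+O(N^{-1/2})\succeq c\kappa/4 .
\]
Let $Y=I+\cE(I)-\cG$, so that $Y_{\rm free}=\cA_1$ and $\|\cA-(Y-\cM_0)\|=O(1/N)$. By (a), there is a fixed interval $[c_1,C_1]\subset(0,\infty)$ which contains the spectrum of $\cA_1$ and, with high probability, that of $\cA$. This is the first part of \eqref{e:goal}.

For the determinant, $\cA_t^{-1}=(1-t\cL)^{-1}(1-t\cL^*)^{-1}$ and $\cL^*$ annihilates the vacuum, so $(\mathrm{id}\otimes\tau)(\cA_t^{-1})=I$. Also $t\,\partial_t\cA_t=\cA_t-1+t^2\cE(I)$. Therefore
\[
t\,\partial_t(\Tr\otimes\tau)\log\cA_t=(\Tr\otimes\tau)\big(1-\cA_t^{-1}+t^2\cA_t^{-1}\cE(I)\big)=t^2\Tr\cE(I),
\]
and $(\Tr\otimes\tau)\log\cA_1=\frac12\Tr\cE(I)=\frac N2\Tr\cS(I)+O(1)$.

Choose $h$ as in (b) with $h=\log$ on $[c_1,C_1]$. Then $\E\Tr h(Y)=\frac N2\Tr\cS(I)+O(1)$. The Gaussian Poincar\'e inequality bounds the variance of $\Tr h(Y)$ by $\nu^2\E\|h'(Y)\|_2^2=O(1)$. Finally $\cA-Y$ has trace norm $O(1)$, so $\Tr h(\cA)=\Tr h(Y)+O(1)$ by Lidskii's inequality. This proves \eqref{e:goal}.
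\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hard}]
We begin by describing the signal outside a subspace $S$. Let the columns of $O\in\R^{n\times N}$ be an orthonormal basis of $S^\perp$, with $N\ge r$. Let $A$ have columns in $S$, put $Q=\mu^{-2}A^\top A$, and let $\Sigma\succ0$. After choosing an orthonormal basis of $S$, the space $\cH_j(S)$ is a direct sum of copies of $\otimes^j\R^N$, indexed by a set $I_j$. For $U\in\R^{N\times r}$, the component of $\Phi(A+OU\Sigma^{1/2})$ in it has the form
\begin{equation}\label{e:cores}
(U^{\otimes j}B_\alpha)_{\alpha\in I_j},
\end{equation}
with cores $B_\alpha\in\otimes^j\R^r$ that are computed from $S$, $A$ and $\Sigma$. Apply \eqref{e:kernel} to two such matrices $U,U'$ with $U^\top U'=R$. It shows that $\sum_{\alpha\in I_j}\ip{B_\alpha,R^{\otimes j}B_\alpha}$ is the part of degree $j$ of the polynomial $R\mapsto\xi_n(\mu^2Q+\Sigma^{1/2}R\Sigma^{1/2})$. For bounded $Q$ and $\Sigma$ this gives
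\begin{equation}\label{e:size}
\sum_{\alpha\in I_j}\|B_\alpha\|_2^2=O(\mu^{4-2j}).
\end{equation}
For $j=2$ the sum equals $\frac12\ip{R,\cS(R)}$, where $\cS$ is the map \eqref{e:S} of the family $(B_\alpha)_{\alpha\in I_2}$. Hence this map is
\begin{equation}\label{e:hess}
\cS_{Q,\Sigma}(R)=\Sigma^{1/2}\,\nabla^2\xi(Q)\big[\Sigma^{1/2}R\Sigma^{1/2}\big]\,\Sigma^{1/2}.
\end{equation}
In particular $\cS_{Q,\Sigma}$ has the form \eqref{e:S} for all $Q\succeq0$ and $\Sigma\succ0$.

\begin{claim}\label{cl:stable}
For almost every $\delta\in(0,\delta_0)$ the following holds. Let $Q_*=Q(\delta)$, $\Sigma_*=I-\omega Q_*$ and $\cS_*=\cS_{Q_*,\Sigma_*}$. There are $\kappa\in(0,1)$ and $R_*\succ0$ with $\cS_*(R_*)\preceq(1-\kappa)R_*$ and $\|\cS_*\|\le1-\kappa$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:stable}]
The monotone function $Q(\delta)$ has a derivative $\dot Q\succeq0$ almost everywhere. It satisfies $Q(\delta)=f_\delta(Q(\delta))$, so $\Sigma_*=(I+\omega(\Gamma(Q_*)+\delta I))^{-1}\succ0$. Differentiating the fixed point equation gives $\dot Q=\Sigma_*(I+\nabla^2\xi(Q_*)[\dot Q])\Sigma_*$. For $R_*=\Sigma_*^{-1/2}\dot Q\Sigma_*^{-1/2}\succeq0$ this reads
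\[
R_*=\Sigma_*+\cS_*(R_*).
\]
Thus $R_*\succeq\Sigma_*\succ0$, and $\cS_*(R_*)\preceq(1-\kappa)R_*$ for some $\kappa\in(0,1)$.

By \eqref{e:S}, the complex linear extension of $\cS_*$ preserves the order on Hermitian matrices. Each Hermitian $R$ lies between two multiples of $R_*$, so $\|\cS_*^j(R)\|=O((1-\kappa)^j)$. Hermitian matrices span all complex matrices, so the spectral radius of $\cS_*$ is at most $1-\kappa$. As $\cS_*$ is self-adjoint, this radius is its norm.
\end{proof}

Fix such a $\delta$ with $Q_*\preceq Q_\amp+(\zeta/2)I$. Add the observations $\sqrt\delta\,\mu v_a+z_a$ to the model; the estimator ignores them. From now on $\Phi,\xi,\Gamma$ refer to the enlarged model. Its state evolution map, which we call $f$, is the old $f_\delta$, and $\nabla^2\xi$ is unchanged.

We define a nested sequence that uses the signal. Given $S_t$, put
\[
A_t=P_tV,\qquad W_t=P_t^\perp V,\qquad \Sigma_t=W_t^\top W_t=I-A_t^\top A_t,\qquad \widehat Q_t=\mu^{-2}A_t^\top A_t .
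\]
Since $A_t^\top V=A_t^\top A_t$, formula \eqref{e:field} becomes $J_t^*\X=W_t\Delta_t+n^{-1/2}P_t^\perp G_t\Delta_t^{1/2}$. Let $\Pi_t$ be the projection on the range of $\Delta_t$, and let $G_t'\in\R^{n\times r}$ be an auxiliary standard Gaussian matrix. With ${}^+$ denoting the pseudoinverse, set
\[
Y_t=(J_t^*\X)(\Delta_t^{1/2})^++n^{-1/2}P_t^\perp G_t'(I-\Pi_t),\qquad S_{t+1}=S_t+\operatorname{range}Y_t .
\]
After renaming $G_t\Pi_t+G'_t(I-\Pi_t)$ as $G_t$, which is again standard Gaussian and independent of the past, we have
\begin{equation}\label{e:Y}
Y_t=W_t\Delta_t^{1/2}+n^{-1/2}P_t^\perp G_t,\qquad J_t^*\X=Y_t\Delta_t^{1/2}.
\end{equation}
We stop at $t_*=2\lceil\log n\rceil^2$. Almost surely $\dim S_t=rt$. Let $\cF_t$ consist of $(S_s,A_s)_{s\le t}$, of $(G_s')_{s<t}$, and of the projection of $\X$ on $\cK_{t-1}$. The past at time $t$ is then $(\cF_t,V)$.

\begin{claim}\label{cl:inv}
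Given $\cF_t$, the law of $V$ is invariant under the orthogonal maps that fix $S_t$ pointwise.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:inv}]
This is clear for $t=0$. Assume it for $t$. By Lemma \ref{l:J}, the component of $\X$ in $\cK_t\ominus\cK_{t-1}$ is
\begin{equation}\label{e:new}
\text{(projection of $\Phi(A_t)$)}+J_t(W_t)+\text{(noise independent of the past)}.
\end{equation}
The first term is determined by $\cF_t$ and is orthogonal to the range of $J_t$. The number $\|J_t(W_t)\|_2^2=\ip{\Delta_t,\Sigma_t}$ is determined by $\cF_t$ as well. So observing \eqref{e:new} multiplies the conditional density of $V$ by a constant times $\exp(n\ip{J_t^*\X,W_t})$, and observing $G_t'$ does not change it. By \eqref{e:Y} the columns of $J_t^*\X$ lie in $S_{t+1}$. The new law is thus invariant under the maps that fix $S_{t+1}$ pointwise. These maps preserve $A_{t+1}$, so the invariance survives conditioning on $A_{t+1}$.
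\end{proof}

\begin{claim}\label{cl:conv}
We have $\widehat Q_{t_*}\to Q_*$ in probability, and $\|\Delta_{t_*}\|=O_\bP(1/n)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:conv}]
Put $\eta=\log n/\sqrt n$. Let $\Omega_t$ be the event that $\|W_s^\top G_s\|\le\log n$ and $\|n^{-1}G_s^\top P_s^\perp G_s-I\|\le\eta$ for all $s<t$. It is determined by the past at time $t$, and $\bP(\Omega_{t_*})\to1$ by Gaussian concentration. The increments are
\begin{equation}\label{e:D}
D_{t+1}:=\Sigma_t-\Sigma_{t+1}=W_t^\top Y_t(Y_t^\top Y_t)^{-1}Y_t^\top W_t\succeq0 .
\end{equation}

Suppose that $\Omega_{t+1}$ holds, that $\|\widehat Q_s\|\le\|Q_*\|+1$ for all $s\le t$, and that $\|\Sigma_s^{-1}\|\le C'$ for all $s\le t$, where $C'$ is a large constant. For these $s$ we have $\|\Delta_s\|=O(\mu^2)$, and by \eqref{e:Y},
\[
W_s^\top Y_s=\Sigma_s\Delta_s^{1/2}+O(\eta),\qquad Y_s^\top Y_s=I+\Delta_s^{1/2}\Sigma_s\Delta_s^{1/2}+O(\eta).
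\]
By \eqref{e:D} and the Woodbury identity, $\Sigma_{s+1}=(\Sigma_s^{-1}+\Delta_s)^{-1}+O(\mu\eta)$. We invert this relation and sum over $s\le t$. The sum of the $\Delta_s$ telescopes, and we get
\[
\Sigma_{t+1}^{-1}=I+\mu^2\Gamma(\widehat Q_t)+O(t_*\mu\eta).
\]
So $\|\Sigma_{t+1}^{-1}\|\le C'$ for large $n$. Since $t_*\eta/\mu\to0$, we also get $\widehat Q_{t+1}=f(\widehat Q_t)+o(1)$, with a deterministic error bound that is uniform in $t<t_*$.

The derivative of $f$ at $Q_*$ is $R\mapsto\Sigma_*\nabla^2\xi(Q_*)[R]\Sigma_*$. By Claim \ref{cl:stable}, $f$ is a strict contraction on a small ball around $Q_*$ in the norm $\|\Sigma_*^{-1/2}R\Sigma_*^{-1/2}\|_2$. The iterates $f^t(0)$ increase to $Q_*$, so they enter the interior of this ball after a fixed number of steps. For large $n$ the $\widehat Q_t$ follow them into the ball and then stay there. The bounds supposed above therefore hold by induction, and
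\begin{equation}\label{e:close}
\widehat Q_t=Q_*+o(1),\quad \Sigma_t=\Sigma_*+o(1)\qquad\text{on $\Omega_t$, uniformly for }t_*/2\le t\le t_* .
\end{equation}

For the finer estimate let $t>t_*/2$. Since $D_t=\mu^2(\widehat Q_t-\widehat Q_{t-1})$, \eqref{e:close} gives
\begin{equation}\label{e:lin}
\Delta_t=\nabla^2\xi(Q_*)[D_t]+o(\|D_t\|)\qquad\text{on }\Omega_t .
\end{equation}
On $\Omega_{t+1}$ we have $Y_t^\top Y_t\succeq(1-o(1))I$, hence $D_{t+1}\preceq(1+o(1))W_t^\top Y_tY_t^\top W_t$. By \eqref{e:Y},
\[
\E\big[W_t^\top Y_tY_t^\top W_t\mid\cF_t,V\big]=\Sigma_t\Delta_t\Sigma_t+\frac rn\Sigma_t .
\]
Let $\psi(D)=\ip{R_*,\Sigma_*^{-1/2}D\Sigma_*^{-1/2}}$. For $D\succeq0$ we have $\psi(D)\asymp\|D\|$, and by Claim \ref{cl:stable},
\[
\psi\big(\Sigma_*\nabla^2\xi(Q_*)[D]\Sigma_*\big)=\ip{\cS_*(R_*),\Sigma_*^{-1/2}D\Sigma_*^{-1/2}}\le(1-\kappa)\psi(D).
\]
Combining these facts, for large $n$ and $t_*/2<t<t_*$,
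\[
\E\big[\psi(D_{t+1})\bm1_{\Omega_{t+1}}\big]\le(1-\kappa/2)\,\E\big[\psi(D_t)\bm1_{\Omega_t}\big]+C/n .
\]
As $\|D_t\|\le1$ and $t_*\gg\log n$, we get $\E[\psi(D_{t_*})\bm1_{\Omega_{t_*}}]=O(1/n)$. Markov's inequality and \eqref{e:lin} finish the proof.
\end{proof}

We drop the index $t_*$ from $\cF,S,A,W,\Sigma$, and put $N=n-rt_*$. Consider the cores \eqref{e:cores} for these $S,A,\Sigma$. We multiply the components of $\X$ in $\cH_j(S)$, $j\ge2$, and their cores by $\sqrt{n/N}=1+o(1)$, so that their noise is in dimension $N$. Call $\cF$ \emph{good} if $\Sigma\succ0$, if $\|\widehat Q_{t_*}\|\le\|Q_*\|+1$, and if the family $(B_\alpha)_{\alpha\in I_2}$ has $\|\cS\|\le1-\kappa/2$. By \eqref{e:hess} and Claims \ref{cl:stable} and \ref{cl:conv}, $\cF$ is good with high probability. All measures below are restricted to this event.

By Claim \ref{cl:inv} we may write
\[
W=OU^\circ\Sigma^{1/2},\qquad U^\circ=U(U^\top U)^{-1/2},
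\]
where $U\in\R^{N\times r}$ has independent $\cN(0,1/N)$ entries and is independent of $\cF$. Given $\cF$ and $U$, the data consist of four independent parts:
\begin{itemize}
\item[(i)] the component in $\cK_{t_*-1}$, which is recorded in $\cF$;
\item[(ii)] the component \eqref{e:new} at $t=t_*$;
\item[(iii)] the matrices $M_\alpha=U^\circ B_\alpha(U^\circ)^\top+\Z_\alpha$, for $\alpha\in I_2$;
\item[(iv)] the tensors $(U^\circ)^{\otimes j}B_\alpha+\Z_\alpha$, for $\alpha\in I_j$ and $3\le j\le k$.
\end{itemize}
Let $\bP_0$ be this law of $(\cF,U,\X)$. Define $\bP_1$ by deleting the term $J_{t_*}(W)$ from (ii) and replacing $U^\circ$ by $U$ in (iii). Define $\bP_2$ from $\bP_1$ by drawing $(U,M)$, given $\cF$, from the measure $\bQ$ of Lemma \ref{l:matrix}. The conditional law of (i), (ii) and (iv) given $(\cF,U,M)$ is the same under $\bP_1$ and $\bP_2$. We include the independent randomness of the estimator in all three measures.

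\begin{claim}\label{cl:contig}
If $\bP_2(E_n)\to0$ for events $E_n$, then $\bP_0(E_n)\to0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:contig}]
Lemma \ref{l:matrix} gives $\bP_1(E_n)\to0$. The law of $(\cF,U)$ is the same under $\bP_0$ and $\bP_1$. Given $(\cF,U)$, parts (ii)--(iv) are Gaussian with the same covariance under both, and their coordinates have variance of order $1/n$. The means differ by $O_\bP(n^{-1/2})$ in Euclidean norm. In (ii) this holds because $\|J_{t_*}(W)\|_2^2=\ip{\Delta_{t_*},\Sigma}=O_\bP(1/n)$ by Claim \ref{cl:conv}. In (iii) it follows from $\|U-U^\circ\|=O_\bP(n^{-1/2})$ and \eqref{e:size}. Hence $d\bP_0/d\bP_1$ is bounded in $\bP_0$-probability, and $\bP_0(E_n)\to0$.
\end{proof}

Let $\widehat v$ be an efficient estimator, fix $c>0$, and consider
\[
E_n=\big\{\|U^\top O^\top\widehat v\|_2\ge c\mu,\quad\|U^\top U-I\|\le1/2\big\}.
\]
We show that $\bP_2(E_n)\to0$ by constructing an algorithm as in Lemma \ref{l:list}. It has $d=rN$ and a large constant $B$, and proceeds as follows on input $(\T_j)$.
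\begin{enumerate}
\item Generate a signal and data from the model, independently of the input. Compute $\cF$ from them and discard everything else. Stop if $\cF$ is not good. Form part (i), and form part (ii) without $J_{t_*}(W)$, using fresh noise.
\item Draw the matrices $M_\alpha$ of part (iii) as pure noise, and draw $\rho>0$ with $N\rho^2\sim\chi^2_d$. Stop unless $\cA\succeq c_1I$ and $\rho\le2\sqrt r$. The second condition fails with probability $o(1)$.
\end{enumerate}
For the analysis, define $U=\rho\,\cA^{-1/2}x\in\R^{N\times r}$. Since $\rho x\sim\cN(0,I_d/N)$, the triple $(\cF,U,M)$ has its law under $\bP_2$, up to that event of probability $o(1)$. The algorithm does not know $U$. It does know the linear map $x\mapsto U$, whose norm is bounded by a constant.

Let $\Lambda$ be an $r\times r$ matrix with $\|\Lambda\|\le2$. The $a$-th column of $U\Lambda$ equals $L_ax$ for a known matrix $L_a$ of bounded norm. Hence
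\[
\big((U\Lambda)^{\otimes j}B_\alpha\big)_{\alpha\in I_j}=\Psi_j\,x^{\otimes j},\qquad
\Psi_j=\Big(\sum_{a_1,\dots,a_j}B_\alpha(a_1,\dots,a_j)\,L_{a_1}\otimes\cdots\otimes L_{a_j}\Big)_{\alpha\in I_j}.
\]
By \eqref{e:size} we can fix $B$ so that $\|\Psi_j\|\le b_j:=B\mu^{2-j}$ in all cases.
\begin{enumerate}
\setcounter{enumi}{2}
\item For every $\Lambda$ in an $n^{-k}$-net of $\{\|\Lambda\|\le2\}$ of polynomial size, do the following. Form part (iv) as $b_j^{-1}\Psi_j\T_j$ plus an independent centered Gaussian with covariance
\[
N^{-1}I-(b_j^2d)^{-1}\Psi_j\Psi_j^\top\succeq0 .
\]
Assemble $\X$ from the four parts and compute $\widehat v$. For $1\le a\le r$, normalize the vector $y_a=\rho\,\cA^{-1/2}(O^\top\widehat v\otimes e_a)$, if it is nonzero, and add it to the list.
\end{enumerate}
This takes polynomial time. In step 3, part (iv) equals $((U\Lambda)^{\otimes j}B_\alpha)_\alpha$ plus noise in dimension $N$.

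If $\|U^\top U-I\|\le1/2$, some point $\Lambda_*$ of the net is within $n^{-k}$ of $(U^\top U)^{-1/2}$. It can be chosen as a function of $U$, so it is independent of the noise in $(\T_j)$. For $\Lambda=\Lambda_*$, the mean of part (iv) differs from its mean under $\bP_2$ by $O(\mu^{2-k}n^{-k})=o(n^{-1/2})$. Given $(\cF,M,\rho,x)$, the two laws of $\X$ are therefore within total variation distance $o(1)$.

Thus $E_n$ occurs in the run with $\Lambda_*$ with probability at least $\bP_2(E_n)-o(1)$. The number $\ip{y_a,x}$ is the $a$-th entry of $U^\top O^\top\widehat v$, and $\|y_a\|_2\le C$. On $E_n$ the list then contains a vector whose correlation with $x$ is at least $c\mu/(C\sqrt r)$ in absolute value. Lemma \ref{l:list} gives $\bP_2(E_n)\to0$.

By Claim \ref{cl:contig}, $\bP_0(E_n)\to0$ for every $c>0$. Under $\bP_0$ we have $U^\top U\to I$, so $\|W^\top\widehat v\|_2=o_\bP(\mu)$. With Claim \ref{cl:conv} we conclude that, uniformly over unit vectors $a$,
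\[
|\ip{\widehat v,Va}|\le\|Aa\|_2+\|W^\top\widehat v\|_2=\mu\big((a^\top Q_*a)^{1/2}+o_\bP(1)\big).
\]
Since $Q_*\preceq Q_\amp+(\zeta/2)I$, Theorem \ref{t:hard} follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:one}}

\begin{proof}[Proof of Theorem \ref{t:one}]
The model \eqref{e:mixed} is \eqref{e:gen} with $r=\mu=1$. If $f(q)<q$, then $f_\delta(q)<q$ for small $\delta$, so $Q(\delta)\le q$ by monotonicity. Conversely $f(Q(\delta))<f_\delta(Q(\delta))=Q(\delta)$ for $\delta>0$, so $Q(\delta)\ge q_\amp$. Hence $Q_\amp=q_\amp$, and the bounds in parts 1 and 2 are Theorems \ref{t:alg} and \ref{t:hard}.

The limit of $q_t$ is a monotone function of $\beta_1^2$, and $q_\amp$ is its right limit. They agree outside a countable set. For part 3, take $\beta_1=\beta_2=0$ and $\beta_3=\dots=\beta_k=b$. Then $f(q)=O(q^2)$, so $q_\amp=0$, and the bound is the statement of Assumption \ref{a:const}.
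\end{proof}

\subsection{Proof of Corollaries \ref{c:mt}, \ref{c:warm} and \ref{c:warmr}}

\begin{proof}[Proof of Corollary \ref{c:mt}]
For constant $\beta_k$ we have $f(q)=2\beta_2^2q+O(q^2)$, so $q_\amp=0$. For the second statement take $\mu=n^{-1/4+\varepsilon/(k-2)}$, so that $\beta_k=\mu^{2-k}$. Then $f_\delta(q)=\delta+2\beta_2^2q+kq^{k-1}$. The model is bounded with $Q_\amp=0$, and Theorem \ref{t:hard} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:warmr}]
Here $\omega=0$ and $\xi(Q)=\sum_{i,j}(m_im_jQ_{ij}+\theta_i\theta_jQ_{ij}^k)$. The diagonal entries in \eqref{e:ser} evolve separately, by
\[
q\mapsto m_j^2+\delta+k\theta_j^2q^{k-1}.
\]
The equation $s=1+gs^{k-1}$ has a positive solution if and only if $g\le\max_{s>0}(s-1)/s^{k-1}=k\thc^2$. After rescaling, the $j$-th entry is therefore bounded in $t$ if and only if $\theta_j^2(m_j^2+\delta)^{k-2}\le\thc^2$. If $\theta<\thc$, the model is bounded and Theorem \ref{t:hard} applies.

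Let $\theta>\thc$, and fix $\gamma\in(0,1/2)$ with $(1-\gamma)\theta>\thc$. Put $K=4/(c_0\gamma)$, with $c_0$ from \eqref{e:power}. Let $i_*=O(\log n)$ be the largest integer with $2^{i_*}K\mu\le c_0$. Split $\X$ into copies with weights $1-\gamma$, $\gamma$, and $\gamma2^{-i}$ for $1\le i\le i_*$. The squares of these weights sum to less than one.

For $y$ and the first copy, state evolution is unbounded. So Theorem \ref{t:alg} gives a unit vector $u_0$ with $\|V^\top u_0\|_2\ge K\mu$ with high probability. Obtain $u_i$ from $u_{i-1}$ by a step of power iteration on the copy of weight $\gamma2^{-i}$. If $\|V^\top u_{i-1}\|_2\ge2^{i-1}K\mu$, then since $k\ge3$,
\[
\gamma2^{-i}\mu^{2-k}\|V^\top u_{i-1}\|_2^{k-1}\ge\gamma2^{-i}(2^{i-1}K)^2\mu=2^iK\mu/c_0 .
\]
By \eqref{e:power}, $\|V^\top u_i\|_2\ge2^iK\mu$. Hence $\|V^\top u_{i_*}\|_2\ge c_0/2$ with high probability. A last step on the copy of weight $\gamma$, whose strength tends to infinity, gives $\|V^\top\widehat v\|_2\to1$.
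\end{proof}

\begin{proof}[Proof of Corollary \ref{c:warm}]
Part 1 is Corollary \ref{c:warmr} with $r=m_1=1$. For part 2, $f_\delta(q)=1+\delta+k\theta^2q^{k-1}$. When $\theta<\thc$, the smallest positive root $s$ of $f_0(q)=q$ is simple. So $Q_t\to s$ and $Q_\amp=s$, and Theorems \ref{t:alg} and \ref{t:hard} give the two bounds.
\end{proof}

\end{document}
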